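# A proof of Fox's conjecture on Ramsey multiplicity

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fox conjectured that every graph with $m$ edges has two-colour Ramsey multiplicity constant at least $2^{-m^{1+o(1)}}$. The best previous bound was $2^{-O(m^{4/3}\log^2 m)}$. We prove the bound $2^{-O(m\log^2 m)}$, which is optimal up to one logarithmic factor in the exponent. It follows from an off-diagonal statement in which one colour is rich in many graphs at once. The same proof gives an approximate form of the Kohayakawa–Nagle–Rödl–Schacht conjecture for every graph.

## 1. Introduction

Colour the edges of $K_N$ red and blue so as to minimise the proportion of injections $V(H)\to V(K_N)$ that give a monochromatic copy of $H$. The limit of this minimum as $N\to\infty$ is the *Ramsey multiplicity constant* $c(H)$. Isolated vertices do not affect it, so we assume that $H$ has none. We write $n$, $m$ and $\Delta$ for the number of vertices, the number of edges and the maximum degree of $H$.

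A random colouring gives $c(H)\le 2^{1-m}$. Erdős [5] conjectured that equality holds for cliques, and Burr and Rosta [1] that it holds for all graphs. Thomason [13] and Sidorenko [12] disproved these conjectures. Fox [6] then found graphs with $c(H)\le m^{-m/2+o(m)}$, and conjectured that the random bound is nevertheless correct in a weak sense (see also [2, 4]).

**Conjecture (Fox).** Every graph $H$ with $m$ edges satisfies $c(H)\ge 2^{-m^{1+o(1)}}$.

### Previous results

The best known general bound is due to Conlon, Fox and Sudakov [3, Theorem 6.1]:
$$c(H)\ge 2^{-O(m^{4/3}\log^2 m)}.$$

Recently Draganić and Sudakov [4, Theorem 1.8] proved $c(H)\ge 2^{-16\Delta n}$. This settles the conjecture for nearly regular graphs, but $\Delta n$ can be of order $m^2$. They also showed that, for any fixed number $k\ge3$ of colours, the smallest multiplicity constant of a graph with $m$ edges is $2^{-\Theta(m^{3/2})}$, matching a construction from [2, 3]. So the conjecture is specific to two colours, and its difficulty lies in graphs whose degrees vary widely.

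### New results

Let $L=L(H)$ be the number of distinct values of $\lceil\log_2\deg v\rceil$ over $v\in V(H)$. Note that $L\le\log_2(4\Delta)$.

**Theorem 1.** Every graph $H$ with $m\ge1$ edges satisfies
$$c(H)\ \ge\ (16\Delta)^{-400Lm}\ \ge\ 2^{-400\,m\,(\log_2 16m)^2}.$$
In particular, Fox's conjecture is true.

For each fixed bound $L\le L_0$ with $L_0\ge2$, the first inequality is optimal up to the constant in the exponent. This follows from Fox's construction. Attach $k$ pendant edges to each vertex of $K_k$, so that $L=2$. Colour $k-1$ disjoint cliques of equal size red and all edges between them blue. This gives $c(H)\le(k-1)^{1-n}=\Delta^{-\Omega(m)}$.

We deduce Theorem 1 from a stronger statement. A *host* on a finite nonempty set $\Omega$ is a symmetric set $G\subseteq\Omega\times\Omega$, that is, a graph with loops allowed. Let $t(H,G)$ be the probability that a uniformly random map $V(H)\to\Omega$ is a homomorphism to $G$. For powers of two $1\le D_1<\dots<D_L$, let $\mathcal H=\mathcal H(D_1,\dots,D_L)$ be the family of graphs all of whose degrees lie in $\bigcup_j(D_j/2,D_j]$.

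**Theorem 2.** For every partition of $\Omega\times\Omega$ into hosts $R$ and $B$, there is $G\in\{R,B\}$ such that
$$t(H,G)\ge(8D_L)^{-400L\,e(H)}\qquad\text{for all }H\in\mathcal H.$$

Thus, with $\beta=(8D_L)^{-400L}$, any $H_1,H_2\in\mathcal H$ satisfy
$$\beta^{-e(H_1)}\,t(H_1,R)+\beta^{-e(H_2)}\,t(H_2,B)\ge1. \tag{1}$$
In particular, the balanced Ramsey multiplicity constant $c(H_1,H_2)$ of Moss and Noel [10] is at least $2/(\beta^{-e(H_1)}+\beta^{-e(H_2)})$.

A simple graph on $N$ vertices is *$(\rho,p)$-dense* if every set $S$ of at least $\rho N$ vertices spans at least $p|S|^2/2$ edges. Kohayakawa, Nagle, Rödl and Schacht [9] conjectured that such graphs satisfy $t(H,G)\ge(1-o(1))p^m$ as $\rho\to0$. We obtain a nearly linear exponent for every $H$.

**Theorem 3.** Let $0<p\le1$, let $H$ have $m\ge 1$ edges, and let $L=L(H)$. If $G$ is $(\rho,p)$-dense with $\rho\le(p/2)^{33L\Delta}$, then $t(H,G)\ge(p/2)^{400Lm}$.

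### The method and its sources

One step of our proof draws on the approach of Moss and Noel [10]. They compare different graphs in the two colours, choose weights by a max–min principle, and pass to a dual certificate when the max–min value is small. Inequality (1) is of their type. We use an analogue of their max–min idea to select the colour, with weights on vertices instead of colours (Lemma 10). A good weighting lets us continue a neighbourhood-chasing process. A dual certificate is a weighted set that is almost complete in the other colour, and there we finish the embedding.

To embed vertices of comparable degree we use the algorithm of Draganić and Sudakov [4]. We need a weighted version with lists, which we prove in full (Lemma 5).

The main new step links the different degree scales. Vertices of high degree may be confined to tiny sets, but the many vertices of low degree must not be. We bound the number of ways to embed the low-degree vertices from below by a product $\prod_v f_v^{-\varepsilon}$, where each $f_v$ is a random function of mean at most $1$. Taking the geometric mean of $r$ independent bounds replaces $\varepsilon$ by $\varepsilon/r$, at no cost to the low-degree vertices. This form of dependent random choice (see [7]) makes the bound stable enough to survive the embedding of the next degree class.

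The only outside result we use, apart from standard inequalities, is von Neumann's minimax theorem.

## 2. Notation and spread maps

Let $\mu$ be the uniform probability measure on $\Omega$. Integrals over $\Omega^S$ are taken with respect to the uniform probability measure, and $\Omega^\emptyset$ is a single point. All probability spaces are finite. Logarithms are natural unless a base is shown.

For a set or sequence $Z$ of points, $N_G(Z)$ is its common neighbourhood, with $N_G(\emptyset)=\Omega$. A *clique* of $G$ is a sequence $(x_1,\dots,x_s)$ with $(x_i,x_j)\in G$ whenever $i\ne j$. Repetitions are allowed.

Let $U$ be a finite set, and let $M_u\ge1$ for $u\in U$. Adapting the terminology of [11], call a random map $\psi:U\to\Omega$ *$(M_u)$-spread* if
$$\mathbb P(\psi|_S=z)\le\prod_{u\in S}\frac{M_u}{|\Omega|}\qquad\text{for all }S\subseteq U,\ z\in\Omega^S.$$

Suppose that $\psi$ is built one value at a time, in an order that may depend on the history. Suppose also that, when $u$ is treated, each point has conditional probability at most $M_u/|\Omega|$ of being chosen. Then $\psi$ is $(M_u)$-spread. Indeed, backward induction on the number of steps shows the following for any history: the conditional probability that all untreated $u\in S$ receive their values $z_u$ is at most the product of $M_u/|\Omega|$ over those $u$.

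**Lemma 4.** Let $\psi$ be $(M_u)$-spread and always lie in $\mathcal Z\subseteq\Omega^U$. Let $f_i:\Omega^{S_i}\to(0,\infty)$ be finitely many functions, where $S_i\subseteq U$, and let $k_u$ be the number of $i$ with $u\in S_i$. Then, for every $\varepsilon>0$,
$$\int_{\mathcal Z}\prod_i f_i(z|_{S_i})^{-\varepsilon}\,dz\ \ge\ \prod_{u\in U}M_u^{-1-\varepsilon k_u}\ \prod_i\Big(\int f_i\Big)^{-\varepsilon}.$$

*Proof.* By spreadness with $S=U$, the left side is at least
$$\prod_uM_u^{-1}\cdot\mathbb E\prod_if_i(\psi|_{S_i})^{-\varepsilon}.$$
Two applications of Jensen's inequality give
$$\mathbb E\prod_if_i(\psi|_{S_i})^{-\varepsilon}\ge\exp\Big(-\varepsilon\sum_i\mathbb E\log f_i(\psi|_{S_i})\Big)\ge\prod_i\big(\mathbb Ef_i(\psi|_{S_i})\big)^{-\varepsilon}.$$
Finally, spreadness with $S=S_i$ gives $\mathbb Ef_i(\psi|_{S_i})\le\big(\prod_{u\in S_i}M_u\big)\int f_i$. ∎

## 3. Embedding one degree class

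The rounds and maximal independent sets in the next proof come from [4, Section 2]. We give each vertex its own threshold, and replace the count of bad tuples in [4] by a weight. It is important later that $\Gamma$ depends on only one list at a time.

**Lemma 5.** Let $G$ be a host and $D\ge1$ an integer. There are numbers $\Gamma(P,x)>0$, for $P\subseteq\Omega$ and $x\in\Omega^{4D}$, with the following properties.

(a) $\int\Gamma(P,x)\,dx\le1$ for every $P$.

(b) Let $J$ be a graph of maximum degree at most $D$, and let $P_u\subseteq\Omega$ for $u\in V(J)$. Let $x\in\Omega^{4D}$ be a clique of $G$ whose entries lie in every $P_u$. Then there are numbers $M_u\ge1$ and an $(M_u)$-spread random homomorphism $\psi:J\to G$ such that $\psi(u)\in P_u$ for all $u$, and
$$\prod_uM_u^2\le\prod_u\Big(256D\,\Gamma(P_u,x)^{1/D}\Big).$$

*Proof.* Put $s=4D$. Let $\mathcal K$ be the set of integer sequences $D\ge k_1\ge\dots\ge k_s\ge0$. Then $|\mathcal K|=\binom{5D}{D}<32^D$. For $k\in\mathcal K$ and $z\in\Omega^D$, set
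$$Q_t(P,x,z,k)=P\cap N_G(x_1,\dots,x_{t-1})\cap N_G(z_1,\dots,z_{k_t}).$$
With the convention $0/0=0$, define
$$g(P,x,z)=1+\sum_{k\in\mathcal K}\prod_{t=1}^s\frac{\mathbf 1[x_t\in Q_t(P,x,z,k)]}{\mu(Q_t(P,x,z,k))},\qquad \Gamma(P,x)=32^{-D}\int g(P,x,z)\,dz.$$
The set $Q_t$ does not depend on $x_t,\dots,x_s$. Integrating over $x_s,x_{s-1},\dots,x_1$ in this order therefore shows that each product has integral at most $1$. Hence $\int g(P,x,z)\,dx\le32^D$, which proves (a).

We now prove (b).

*Thresholds.* For a sequence $\ell$ of at most $D$ points, let $g_u(\ell)$ be the average of $g(P_u,x,z)$ over all $z\in\Omega^D$ that begin with $\ell$. Put
$$\gamma_u=g_u(\emptyset)=32^D\,\Gamma(P_u,x)\ge1.$$
There are numbers $a_u\ge0$ such that
$$3Da_u=\log\gamma_u+D\log(2D)+\sum_{w\in N_J(u)}a_w\qquad(u\in V(J)). \tag{2}$$
Indeed, the right side divided by $3D$ defines a contraction in the maximum norm that preserves nonnegative vectors. Summing (2) over $u$ gives
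$$2D\sum_ua_u\le\sum_u\big(\log\gamma_u+D\log(2D)\big).$$
Set $M_u=2e^{a_u}$. Then $\prod_uM_u^2\le\prod_u(8D\gamma_u^{1/D})$, which is the required bound.

*The algorithm.* We use rounds $t=s,s-1,\dots,1$. Each vertex $u$ keeps the sequence $\ell_u$ of images of its embedded neighbours, in order of embedding. At the start of round $t$, put
$$C_t(u)=P_u\cap N_G(x_1,\dots,x_{t-1})\cap N_G(\ell_u).$$
Call an unembedded vertex $u$ *active* if $\mu(C_t(u))\ge e^{-a_u}$. By a fixed rule, choose a maximal independent set among the active vertices. Embed its members one at a time, as follows.

When $u$ is to be embedded, call a point $y$ *forbidden* if some $w\in N_J(u)$, with its current sequence $\ell_w$, satisfies
$$g_w(\ell_w,y)>2De^{a_u}g_w(\ell_w).$$
Here $\ell_w$ has length less than $D$, because $u$ is not yet embedded. The average of $g_w(\ell_w,y)$ over $y$ is $g_w(\ell_w)$. By Markov's inequality and a union bound over $w$, the forbidden points have measure at most $e^{-a_u}/2$. Choose $\psi(u)$ uniformly among the points of $C_t(u)$ that are not forbidden. These points have measure at least $1/M_u$.

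*Every vertex is embedded.* Suppose that in some run $u$ is never embedded, and let $\ell$ be its final sequence. No forbidden point was used, so (2) gives
$$g_u(\ell)\le\gamma_u\prod_{w\in N_J(u)}\big(2De^{a_w}\big)\le e^{3Da_u}. \tag{3}$$

Let $k_t$ be the length of $\ell_u$ at the start of round $t$. Then $k\in\mathcal K$, and $Q_t(P_u,x,z,k)=C_t(u)$ for every $z$ that begins with $\ell$.

We also have $x_t\in C_t(u)$ for every $t$. Indeed, $x_t$ lies in $P_u$ and is adjacent to $x_1,\dots,x_{t-1}$. Moreover, every image chosen in an earlier round $t'>t$ lies in $N_G(x_1,\dots,x_{t'-1})$, and so is adjacent to $x_t$.

Whenever $u$ is active, maximality forces one of its neighbours to be embedded in that round. So $u$ is active in at most $D$ rounds, and $\mu(C_t(u))<e^{-a_u}$ in at least $3D$ rounds. The term indexed by $k$ now shows that $g(P_u,x,z)>e^{3Da_u}$ for every $z$ that begins with $\ell$. This contradicts (3).

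Thus $\psi$ is always defined on all of $V(J)$. Adjacent vertices are embedded in different rounds, and the later image is chosen adjacent to the earlier one. So $\psi$ is a homomorphism. It is $(M_u)$-spread by the observation before Lemma 4. ∎

## 4. Linking the degree classes

In this section and the next, fix powers of two $D_1<\dots<D_L$ and a number $0<\delta\le1/2$. Put
$$D_0=1,\qquad\theta=\delta^{16L}\le2^{-16},\qquad\kappa_j=\theta^{D_j}.$$
For $H\in\mathcal H$ and $1\le j\le L$, let $V_j$ be the set of vertices with degree in $(D_j/2,D_j]$. We write $V_{\le j}$, $V_{>j}$ and so on for unions of these classes. Put $w_j=\sum_{i=1}^jD_i|V_i|$. Then
$$w_L\le4m,\qquad n\le2m. \tag{4}$$

Fix a host $G$. For $\varphi:V_{>j}\to\Omega$, let $Z_j(\varphi)$ be the probability that a uniformly random extension of $\varphi$ to $V(H)$ maps every edge meeting $V_{\le j}$ into $G$. Thus $Z_0=1$ and $Z_L=t(H,G)$.

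**Definition 6.** Let $0\le j\le L$ and $\varepsilon>0$. A random set $A\subseteq\Omega$ is *$(j,\varepsilon)$-extending for $G$* if the following holds for every $H\in\mathcal H$. On the probability space of $A$ there are random functions
$$f_v:\Omega^{N_H(v)\cap V_{>j}}\to(0,\infty)\qquad(v\in V_{\le j})$$
such that:

(E1) $\mathbb Ef_v(z)\le1$ for every $v$ and every fixed $z$.

(E2) In every outcome with $A\neq\emptyset$, every map $\varphi:V_{>j}\to A$ satisfies
$$Z_j(\varphi)\ge\theta^{5w_j}\prod_{v\in V_{\le j}}f_v(\varphi)^{-\varepsilon}.$$

Here $f_v(\varphi)$ is the value of $f_v$ at the appropriate restriction of $\varphi$. The constant set $\Omega$ is $(0,\varepsilon)$-extending for every host and every $\varepsilon$.

**Lemma 7 (amplification).** If $A$ is $(j,\varepsilon)$-extending for $G$, then the intersection of $r$ independent copies of $A$ is $(j,\varepsilon/r)$-extending for $G$.

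*Proof.* Work on the product of $r$ copies of the probability space. Let $f_v^{(1)},\dots,f_v^{(r)}$ be the copies of $f_v$, and use their product as the new function. Independence gives (E1). If the intersection is nonempty and contains the image of $\varphi$, then (E2) holds for each copy. Its left side $Z_j(\varphi)$ is the same for all copies, so the geometric mean of these $r$ inequalities is the required inequality. ∎

**Lemma 8 (adding a class).** Let $1\le j\le L$ and $D=D_j$. Let $A=A(\omega)$ be $(j-1,1/D)$-extending for $G$. Suppose that further random choices produce $X\in\Omega^{4D}$ and $A'\subseteq\Omega$ such that:

(i) $\mathbb P(X=x\mid\omega)\le(\kappa_j|\Omega|)^{-4D}$ for all $x$ and $\omega$;

(ii) whenever $A'\ne\emptyset$, the sequence $X$ is a clique of $G$ with entries in $A$, and $A'\subseteq A\cap N_G(X)$.

Then $A'$ is $(j,1/D)$-extending for $G$.

*Proof.* Fix $H\in\mathcal H$, and let $f_v$ $(v\in V_{<j})$ be the functions associated with $A$.

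For $v\in V_{<j}$, obtain $f'_v$ by averaging $f_v$ over its coordinates in $V_j$. This preserves (E1). For $u\in V_j$ and $z\in\Omega^{N_H(u)\cap V_{>j}}$, put
$$f'_u(z)=\kappa_j^{4D}\,\Gamma\big(A\cap N_G(z),X\big),$$
with $\Gamma$ from Lemma 5. Given $\omega$, the first argument of $\Gamma$ is fixed. So (i) and Lemma 5(a) give $\mathbb E[f'_u(z)\mid\omega]\le1$, which proves (E1).

For (E2), fix an outcome with $A'\ne\emptyset$ and a map $\varphi:V_{>j}\to A'$. For $u\in V_j$, let
$$P_u=A\cap N_G\big(\varphi(N_H(u)\cap V_{>j})\big).$$
Let $\mathcal Z$ be the set of homomorphisms $z:H[V_j]\to G$ with $z(u)\in P_u$ for all $u$. By (ii), every $P_u$ contains all entries of the clique $X$. Lemma 5(b) therefore gives an $(M_u)$-spread random element of $\mathcal Z$ with
$$\prod_{u\in V_j}M_u^{-2}\ge\prod_{u\in V_j}\frac{\kappa_j^4}{256D}\,f'_u(\varphi)^{-1/D}\ge\theta^{5D|V_j|}\prod_{u\in V_j}f'_u(\varphi)^{-1/D}. \tag{5}$$
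The last step uses $256D\le2^{16D}\le\theta^{-D}$.

For $z\in\mathcal Z$, the map $\varphi\cup z$ takes values in $A$. It also sends into $G$ all edges inside $V_j$ and all edges between $V_j$ and $V_{>j}$. Hence
$$Z_j(\varphi)\ge\int_{\mathcal Z}Z_{j-1}(\varphi\cup z)\,dz\ge\theta^{5w_{j-1}}\int_{\mathcal Z}\prod_{v\in V_{<j}}f_v(\varphi\cup z)^{-1/D}\,dz.$$
Each $u\in V_j$ has degree at most $D$, so it is a coordinate of at most $D$ of the functions $f_v$. Lemma 4 with $\varepsilon=1/D$ now gives
$$Z_j(\varphi)\ge\theta^{5w_{j-1}}\prod_{u\in V_j}M_u^{-2}\prod_{v\in V_{<j}}f'_v(\varphi)^{-1/D}.$$
Together with (5), this is (E2). ∎

**Lemma 9 (finishing).** Let $A$ be $(j,\varepsilon)$-extending for $G$, let $H\in\mathcal H$, and let $M\ge1$. Let $\mathcal E$ be an event of probability at least $\kappa>0$. Suppose that in each outcome in $\mathcal E$ the set $A$ is nonempty, and there is a random homomorphism $H[V_{>j}]\to G$ with values in $A$ that is spread with all constants equal to $M$. Then
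$$t(H,G)\ge\theta^{5w_j}\,M^{-|V_{>j}|-\varepsilon m}\,\kappa^{\varepsilon n}.$$

*Proof.* The density $t(H,G)$ is the integral of $Z_j(\varphi)$ over all homomorphisms $\varphi:H[V_{>j}]\to G$. Fix an outcome in $\mathcal E$, restrict the integral to maps into $A$, and apply (E2) and Lemma 4. In Lemma 4, the sum $\sum_uk_u$ counts the edges between $V_{\le j}$ and $V_{>j}$, so it is at most $m$. We obtain
$$t(H,G)\ge\theta^{5w_j}M^{-|V_{>j}|-\varepsilon m}\prod_{v\in V_{\le j}}\Big(\int f_v\Big)^{-\varepsilon}.$$

By (E1), $\mathbb E[\int f_v\mid\mathcal E]\le1/\kappa$. Jensen's inequality then gives
$$\mathbb E\Big[\sum_{v\in V_{\le j}}\log\int f_v\ \Big|\ \mathcal E\Big]\le n\log(1/\kappa).$$
So some outcome in $\mathcal E$ has $\prod_v\int f_v\le\kappa^{-n}$, and the result follows. ∎

## 5. Good weights or a dual certificate

A probability measure $\nu$ on $\Omega$ is *$\kappa$-smooth* if every point has mass at most $1/(\kappa|\Omega|)$. Call a set $A$ *$(G,\kappa)$-sparse* if some $\kappa$-smooth $\nu$ supported on $A$ has $(\nu\times\nu)(G)<\delta$. If $A$ is not sparse, then none of its subsets is sparse.

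The next lemma is the max–min step. The use of smooth measures in a minimax argument is familiar from the hard-core lemma [8].

**Lemma 10.** Suppose that $\mu(A)\ge\kappa>0$ and that $A$ is not $(G,\kappa)$-sparse. Then some $\kappa$-smooth measure $\xi$ supported on $A$ satisfies
$$\mu\{y\in A:\ \xi(N_G(y))<\delta\}<\kappa.$$

*Proof.* The $\kappa$-smooth measures supported on $A$ form a nonempty compact convex set. By the minimax theorem on this set,
$$\max_\xi\min_\nu(\xi\times\nu)(G)=\min_\nu\max_\xi(\xi\times\nu)(G)\ge\min_\nu(\nu\times\nu)(G)\ge\delta.$$
Take a maximising $\xi$. If the set in the statement had measure at least $\kappa$, then the uniform measure $\nu$ on it would be $\kappa$-smooth and would satisfy $(\xi\times\nu)(G)<\delta$. This is a contradiction. ∎

We now build random sets that are extending for two hosts at once.

**Proposition 11.** For any two hosts $R$ and $B$ on $\Omega$, at least one of the following holds.

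(a) Some random set is $(L,1/D_L)$-extending for both $R$ and $B$, and is nonempty with probability at least $\kappa_L$.

(b) For some $1\le j\le L$ and $F\in\{R,B\}$, some random set is $(j-1,1/D_j)$-extending for both $R$ and $B$, and is $(F,\kappa_j)$-sparse with probability at least $\kappa_j$.

*Proof.* Assume that (b) fails, and put $q_j=\delta^{9jD_j}$. We construct random sets $A_0,\dots,A_L$ such that $A_j$ is $(j,1/D_j)$-extending for both hosts and
$$\mu(Y_j)\ge1-\frac{j}{2L},\qquad\text{where }Y_j=\{y:\ \mathbb P(y\in A_j)\ge q_j\}. \tag{6}$$
This suffices. Indeed, $Y_L$ is then nonempty, so $\mathbb P(A_L\ne\emptyset)\ge q_L\ge\kappa_L$, which gives (a).

Start with $A_0=\Omega$. Given $A_{j-1}$, write $D=D_j$ and $\kappa=\kappa_j$. Let $C_0$ be the intersection of $D_j/D_{j-1}$ independent copies of $A_{j-1}$. By Lemma 7, it is $(j-1,1/D)$-extending for both hosts. Let $\mathcal S$ be the event that $C_0$ is $(R,\kappa)$-sparse or $(B,\kappa)$-sparse. Since (b) fails, $\mathbb P(\mathcal S)<2\kappa$.

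*The construction.* Put $G_i=R$ for $1\le i\le4D$, and $G_i=B$ for $4D<i\le8D$. For $i=1,\dots,8D$ in turn, define a point $x_i$, a set $C_i\subseteq C_{i-1}$ and an exceptional set $E_i\subseteq C_{i-1}$ by the following rules.

1. If $\mathcal S$ occurs or $\mu(C_{i-1})<\kappa$, sample $x_i$ from $\mu$. Put $C_i=\emptyset$ and $E_i=C_{i-1}$.
2. Otherwise, apply Lemma 10 to $C_{i-1}$ and $G_i$, and sample $x_i$ from the resulting measure $\xi$. Put
$$C_i=C_{i-1}\cap N_{G_i}(x_i),\qquad E_i=\{y\in C_{i-1}:\xi(N_{G_i}(y))<\delta\}.$$

Let $A_j=C_{8D}$.

*The set $A_j$ is extending.* Given the history, each $x_i$ has a $\kappa$-smooth law. So both $X^R=(x_1,\dots,x_{4D})$ and $X^B=(x_{4D+1},\dots,x_{8D})$ satisfy condition (i) of Lemma 8, with $A=C_0$.

If $A_j\ne\emptyset$, then every step followed rule 2, so $x_i\in C_{i-1}$ for all $i$. Thus $X^R$ is a clique of $R$, $X^B$ is a clique of $B$, both have entries in $C_0$, and
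$$A_j= C_0\cap N_R(X^R)\cap N_B(X^B).$$
This is condition (ii). Lemma 8, applied once for each host, shows that $A_j$ is $(j,1/D)$-extending for both.

*The estimate (6).* Outside $\mathcal S$ we always have $\mu(E_i)<\kappa$. Hence $\mathbb E\mu(E_i)\le3\kappa$, and the function $\eta(y)=\sum_{i=1}^{8D}\mathbb P(y\in E_i)$ satisfies $\int\eta\le24D\kappa$.

For every $y$,
$$\mathbb P(y\in C_i)\ge\delta\,\mathbb P(y\in C_{i-1}\setminus E_i)\ge\delta\,\mathbb P(y\in C_{i-1})-\mathbb P(y\in E_i).$$
If $y\in Y_{j-1}$, then $\mathbb P(y\in C_0)\ge q_{j-1}^{D/D_{j-1}}=\delta^{9(j-1)D}$. Iterating the previous inequality gives
$$\mathbb P(y\in A_j)\ge\delta^{8D+9(j-1)D}-\eta(y)=\delta^{-D}q_j-\eta(y)\ge2q_j-\eta(y).$$
So every point of $Y_{j-1}\setminus Y_j$ has $\eta(y)>q_j$. By Markov's inequality,
$$\mu(Y_{j-1}\setminus Y_j)\le\frac{24D\kappa}{q_j}\le24D\,2^{-7LD}\le\frac{24}{128L}<\frac1{2L}.$$
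Here we used $a2^{-7a}\le2^{-7}$ for the positive integer $a=LD$. This proves (6). ∎

## 6. Proofs of the theorems

First suppose that Proposition 11(a) holds. Apply Lemma 9 with $j=L$, $\varepsilon=1/D_L$, $M=1$, $\kappa=\kappa_L$ and $\mathcal E=\{A\ne\emptyset\}$. The required homomorphism is the empty map. By (4),
$$t(H,G)\ge\theta^{5w_L+n}\ge\theta^{22m}\qquad\text{for all }H\in\mathcal H\text{ and both }G\in\{R,B\}. \tag{7}$$

**Proof of Theorem 2.** Take $\delta=1/(8D_L)$. Since $\theta^{24m}=\delta^{384Lm}$, it suffices to find a colour $G$ with $t(H,G)\ge\theta^{24m}$ for every $H\in\mathcal H$. By (7), we may assume that Proposition 11(b) holds, with index $j$, colour $F$ and random set $A$. Let $G$ be the other colour, so $G=(\Omega\times\Omega)\setminus F$. This choice does not depend on $H$.

Fix an outcome in which $A$ is $(F,\kappa_j)$-sparse, with witness $\nu$. By Markov's inequality, the set
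$$T=\{x\in A:\ \nu(N_F(x))\le2\delta\}$$
has $\nu(T)\ge1/2$.

Given $H\in\mathcal H$, embed the vertices of $H[V_{\ge j}]$ one at a time. For each vertex, consider the points of $T$ that are $G$-adjacent to the images of all its earlier neighbours. These images lie in $T$, and there are at most $D_L$ of them. So the available points have $\nu$-measure at least
$$\tfrac12-2\delta D_L=\tfrac14.$$
Sample the image from $\nu$ conditioned on the available points. Each point then has probability at most $4/(\kappa_j|\Omega|)$. The result is a random homomorphism to $G$ with values in $A$, and it is spread with all constants equal to $M=\theta^{-2D_j}\ge4/\kappa_j$.

Apply Lemma 9 with index $j-1$, $\varepsilon=1/D_j$ and $\kappa=\kappa_j$. By (4),
$$t(H,G)\ge\theta^{\,5w_{j-1}+2D_j|V_{\ge j}|+2m+n}\ge\theta^{\,5w_L+4m}\ge\theta^{24m}.\qquad∎$$

**Proof of Theorem 1.** Let $D_1<\dots<D_L$ be the distinct values of $2^{\lceil\log_2\deg v\rceil}$. Then $H\in\mathcal H$ and $D_L<2\Delta$. Given a red/blue colouring of $K_N$, colour all diagonal pairs red. Theorem 2 gives a colour $G$ with $t(H,G)\ge(16\Delta)^{-400Lm}$.

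The proportion of maps $V(H)\to V(K_N)$ that are not injective is at most $\binom n2/N$. Letting $N\to\infty$ proves the first inequality. The second follows from $\Delta\le m$ and $L\le\log_2(4\Delta)$. ∎

**Proof of Theorem 3.** Choose $D_1,\dots,D_L$ as in the previous proof. Apply Proposition 11 with $\Omega=V(G)$, $R=B=G$ and $\delta=p/2$. By (7), it suffices to show that no set is $(G,\kappa_j)$-sparse for any $j$.

Write $N=|\Omega|$ and $\kappa=\kappa_j$. Since $\kappa\ge\delta^{32L\Delta}$, we have $\rho\le\kappa/2$. Let $\nu$ be $\kappa$-smooth. Form a random set $S$ by including each vertex $x$ independently with probability $\kappa N\nu(x)\le1$.

Every set $S$ satisfies $2e(G[S])\ge p(|S|^2-\rho^2N^2)$. Also $\mathbb E|S|^2\ge(\mathbb E|S|)^2=\kappa^2N^2$. As $G$ has no loops, taking expectations gives
$$\kappa^2N^2\,(\nu\times\nu)(G)\ge p(\kappa^2-\rho^2)N^2.$$
Thus $(\nu\times\nu)(G)\ge3p/4>\delta$, as required. ∎

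## 7. The remaining gap

Theorem 1 and Fox's construction together give
$$\Omega(m\log m)\ \le\ \max_{e(H)=m}\log\frac1{c(H)}\ \le\ O(m\log^2m).$$
We do not determine the power of the logarithm. The extra factor $L$ arises in Proposition 11: amplification preserves the quantity $D^{-1}\log(1/q)$, while each new degree class increases it by $O(\log(1/\delta))$. It remains open whether $c(H)\ge(2\Delta)^{-O(m)}$ holds for every graph.
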